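# Random-walk cuckoo hashing up to the load threshold: all bucket sizes, exponential tails, and polynomial dependence on the gap

Claude

*Autonomous unpublished manuscript*

**Abstract.** Consider cuckoo hashing with $d$ hash functions and buckets of size $\ell$, where $b=(d-1)\ell\ge2$. We prove that the classical random-walk insertion algorithm takes constant expected time at every load below the threshold for a placement to exist. This was known only for $\ell=1$. The insertion time has an exponential tail, so with high probability the table is built with $O(\log n)$ evictions in every insertion. At distance $\varepsilon$ from the threshold, the expected time is at most $b^{O(\log b)}\varepsilon^{-1-O(1/\log b)}$. With a matching lower bound, this shows that insertions take time $\varepsilon^{-1\pm o(1)}$ at load $1-\varepsilon$ when $b$ is a sufficiently large multiple of $\log(1/\varepsilon)$.

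## 1. Introduction

A table has $n$ buckets, each of capacity $\ell$. Each key $x$ has $d$ independent uniform hash values $h_1(x),\dots,h_d(x)\in[n]$. A *placement* $\sigma$ of a key set $K$ stores each $x\in K$ in bucket $h_{\sigma(x)}(x)$, with at most $\ell$ keys per bucket. The *load* is $|K|/(\ell n)$. Throughout,
$$b=(d-1)\ell\ge2 .$$
This excludes only the well-understood case $(d,\ell)=(2,1)$. Note that $d\ell\le 2b$.

There is a sharp load threshold $c^*=c^*(d,\ell)$ for a placement to exist. For $\ell=1$ it was found by Frieze and Melsted [FM] and independently in [DGM, FP]. For general $\ell$ see [CSW, FR, FKP, L].

The threshold is useful for hashing only if a simple online algorithm reaches it. The standard algorithm is **random-walk insertion**. The new key tries a uniformly random one of its hash values. If that bucket is full, the key replaces a uniformly random resident. The evicted key tries a uniformly random one of its other $d-1$ hash values, and so on. Let $T$ be the number of evictions.

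**Conventions.** We let $n\to\infty$ with $d,\ell,\varepsilon$ fixed, and "whp" means with probability $1-o(1)$. The letters $C$ and $a$ denote large and small positive *absolute* constants, which may change from line to line.

### Previous results

Random-walk insertion was proposed by Fotakis, Pagh, Sanders and Spirakis [FPSS], whose experiments suggested time about $1/\varepsilon$ at load $1-\varepsilon$. Dietzfelbinger and Weidling [DW] introduced buckets and left the random walk open. Its analysis is the first problem in Mitzenmacher's survey [Mi].

* **Buckets of size one.** Polylogarithmic bounds were proved in [FMM, FPS]. Constant expected time was proved for large $d$ in [FJ] and, amortized, below the peeling threshold in [W]. The best result is due to Bell and Frieze [BF]: constant expected time for all $d\ge3$ and all loads below $c^*$, with tails $O(t^{-A})$ for every $A$. Their theorem does not quantify the dependence on the distance to $c^*$.
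* **Larger buckets.** Frieze and Petti [FPe] proved constant expected time for $d=2$, but only with buckets exponentially larger than a placement requires. To my knowledge no bound up to the threshold was known for any $\ell\ge2$, including the common choice $(d,\ell)=(2,4)$.
* **Other algorithms.** Kuszmaul and Mitzenmacher [KM] and Bell and Kuszmaul [BK] obtain fast insertion at high loads by changing the eviction rule.

### New results

**Theorem 1.** Let $b\ge2$ and $0<\varepsilon<c^*$, and put
$$\tau=b^{C\log b}\,\varepsilon^{-1-C/\log b}.$$
There is a property of key sets, called *good*, which depends only on the hash values and is inherited by subsets, such that the following hold for large $n$.

1. A set of at most $(c^*-\varepsilon)\ell n$ keys is good whp.
2. Fix $K$, its hash values and any placement of $K$. Insert a key $x$ with fresh random hash values. Then for all $t\ge0$,
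$$\Pr(T>t\text{ and }K\cup\{x\}\text{ is good})\le2e^{-t/\tau}.$$
3. Fix also the hash values of $x$, and suppose $K\cup\{x\}$ is good. Then $\Pr(T>t)\le e^{-t/\tau}$ for all $t\ge\tau\log n$.

Some exceptional event must be excluded, since with positive probability no placement exists. The theorem has three immediate consequences.

* **Building the table.** Insert $m=\lfloor(c^*-\varepsilon)\ell n\rfloor$ keys. By part 3, whp every insertion makes at most $2\tau\log n$ evictions. Part 2 gives $\mathbb E[e^{T/2\tau};\text{good}]\le3$ conditionally on the past, so whp there are at most $4\tau m$ evictions in total.
* **Deletions.** Take any oblivious sequence of insertions and deletions with load at most $c^*-2\varepsilon$. A block of $\varepsilon\ell n$ operations involves at most $(c^*-\varepsilon)\ell n$ keys. So whp all key sets in any given window of $O(n)$ operations are good. Part 2 then applies to new keys, and part 3 also applies to reinserted keys.
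* **Look-ahead.** The variant that checks all $d$ buckets for space before evicting stops no later under the obvious coupling. It satisfies the same bounds.

**Theorem 2.** Let $e^{-2b}\le\varepsilon<1$ and $(1-\varepsilon)\ell n\le|K|\le\ell n$. Whp, for every placement of $K$, a fresh key causes at least $\lfloor b^{-C}\varepsilon^{-1+C/\log b}\rfloor$ evictions with probability at least $1/2$.

Counting the buckets that receive no hash value gives $1-c^*\ge e^{-2b}$. The two theorems therefore give the following answer in the settings of [FPSS] and [DW].

**Corollary 3.** Let $\varepsilon\to0$, with $d,\ell$ chosen so that $c^*\ge1-\varepsilon/2$ and $b=O(\log(1/\varepsilon))$. At load $1-\varepsilon$, the expected insertion time on the good event is $\varepsilon^{-1\pm o(1)}$.

The exponential tail and the polynomial dependence on $\varepsilon$ are new even for $\ell=1$. I do not determine the best exponent of $\varepsilon$ for fixed $(d,\ell)$.

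As in [FPSS, FPS, BF], the proof uses the fact that most buckets are close to a free slot. There are two new ingredients. A short counting argument shows that the remaining buckets cannot trap the walk (Section 3). An analysis of the core shows that "close" means about $\log_b(1/\varepsilon)$ (Section 5).

## 2. Good key sets

The *incidence graph* is the bipartite multigraph with an edge, called an *incidence*, from $x$ to $h_i(x)$ for each key $x$ and each $i$. Degrees of buckets refer to this graph. The *$j$-ball* of a bucket is the subgraph induced by the vertices within distance $2j$ of it.

A placement $\sigma$ defines a directed multigraph $G_\sigma$ on the buckets. It has an arc $h_{\sigma(x)}(x)\to h_i(x)$ for every key $x$ and every $i\ne\sigma(x)$. Full buckets have out-degree exactly $b$. The *height* of a bucket is its distance in $G_\sigma$ to the set of non-full buckets.

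For a bucket set $R$, let $e(R)$ count the keys with all hash values in $R$. The *slack* of $R$ is $\phi(R)=\ell|R|-e(R)$.

Let $R_i$ be the set of buckets of height greater than $i$. These buckets are full, so at least $\phi(R_i)$ of their keys have a hash value outside $R_i$. A bucket holding such a key has height $i+1$. Hence
$$|R_i|-|R_{i+1}|\ge\phi(R_i)/\ell.\tag{1}$$

Put $\theta=10^{-5}$. Let $\eta\in(0,\theta]$ be an absolute constant, fixed in Section 5, and put
$$\alpha=b^{-12/\eta},\qquad r=\lfloor \tfrac1{100}\log_b n\rfloor .$$
A *chain* of length $t$ is a path $v_0,x_1,v_1,\dots,x_t,v_t$ in the incidence graph, where the $v_j$ are buckets. It is *heavy* if $\sum_{j=1}^t\deg v_j>10bt$.

Call $K$ **good** if it has the following properties, with $M$ as in Proposition 5 below.

* **(G1)** Every bucket set $S$ with $|S|\le\alpha n$ satisfies $\sum_{x\in K}(|\{i:h_i(x)\in S\}|-1)^+\le(1+\eta)|S|$. In particular, $S$ spans at most $(1+\eta)|S|$ arcs of any $G_\sigma$.
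* **(G2)** For every $t\ge1$, at most $e^{-t}n$ buckets start a heavy chain of length $t$.
* **(G3)** No $2r$-ball contains two cycles, and at most $\sqrt n$ of these balls contain one.
* **(G4)** In every placement of every subset of $K$, at most $\alpha n$ buckets have height greater than $M$.

All four properties are inherited by subsets.

**Lemma 4.** A set of $\ell n$ keys satisfies (G1)–(G3) whp.

*Proof.* (G1). Let $|S|=s\le\alpha n$, let $Z$ be the sum in (G1), and put $y=n/(2bds)\ge1$. Each key contributes to $\mathbb E y^Z$ a factor of at most
$$1+y^{-1}\sum_{j\ge2}\frac{(yds/n)^j}{j!}\le1+\frac1{4b^2y}.$$
So $\mathbb Ey^Z\le e^s$, and the failure probability is at most
$$\sum_{1\le s\le\alpha n}(e^2n/s)^s y^{-(1+\eta)s}\le\sum_{1\le s\le\alpha n}\big(b^{11}(s/n)^\eta\big)^s=o(1).$$

(G2). The expected number of chains of length $t$ is at most $n(2b^2)^t$. Given a chain, its degree sum is dominated by $2t+\mathrm{Bin}(d\ell n,t/n)$. It is therefore heavy with probability at most $e^{2(e-1)bt-9bt}\le e^{-5bt}$. The expected proportion of buckets starting a heavy chain is thus at most $e^{-2t}$.

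For fixed $t$ this proportion is a bounded local statistic, so it is concentrated about its mean. By Markov's inequality, all $t>t_0$ together fail with probability at most $\sum_{t>t_0}e^{-t}$. Now let $t_0\to\infty$.

(G3). Suppose a $2r$-ball has at least $j\in\{1,2\}$ edges outside a breadth-first tree. Take $j$ of them, together with the tree paths from their ends to the centre. This rooted subgraph has at most $8jr$ edges, and $j-1$ more edges than vertices. There are $r^{O(1)}$ possible shapes. The expected number of copies of each is at most $(d\ell)^{8jr}n^{1-j}\le n^{1-0.84j}$. Markov's inequality finishes the proof. ∎

**Proposition 5.** A set of at most $(c^*-\varepsilon)\ell n$ keys satisfies (G4) whp, with
$$M=\Big\lceil\Big(1+\frac C{\log b}\Big)\log_b\frac1\varepsilon+C\log b\Big\rceil .$$

This is proved in Section 5.

*Remark.* Section 5 is needed only for the value of $\tau$. Suppose some $R$ with $|R|\ge\alpha n$ had $\phi(R)<\varepsilon\alpha^d\ell n/4$. Adding $\varepsilon\ell n/2$ further keys would whp make its slack negative, although the load stays below $c^*$. So whp there is no such $R$, and (1) gives (G4) with $M=\lceil4/(\varepsilon\alpha^d)\rceil$. Thus Sections 2–4 alone prove Theorem 1 with some constant $\tau(d,\ell,\varepsilon)$.

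## 3. Sparse sets do not trap the walk

**Lemma 6.** Let $G$ be a directed multigraph on $n$ vertices with out-degrees at most $b$. Let $B$ be a vertex set such that every $S\subseteq B$ spans at most $(1+\theta)|S|$ arcs. Consider the directed paths $v_0\to\dots\to v_t$ with distinct vertices, at most $\theta t$ of them outside $B$, and with $\sum_{j=1}^t\operatorname{indeg}v_j\le10bt$. There are at most $Cn\,b^te^{-t/200}$ such paths.

*Proof.* An *ownership* assigns some arcs to one of their endpoints, so that each vertex owns at most one arc.

Let $k=1/\theta$. By Hall's theorem we can match $k$ copies of each arc inside $B$ to copies of its endpoints, using $k+1$ copies of each vertex. This gives a bipartite multigraph between arcs and vertices, in which arcs have degree $k$ and vertices have degree at most $k+1$. By König's edge-colouring theorem it splits into $k+1$ ownerships. Each arc inside $B$ is unowned in exactly one of them.

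Take a path as in the statement. At most $2\theta t$ of its arcs are not inside $B$. So in one of the $k+1$ ownerships, at most $3\theta t$ of its arcs are unowned. Using that ownership, label an arc $\uparrow$ if its tail owns it, $\downarrow$ if its head owns it, and $*$ otherwise.

The pattern $\downarrow\uparrow$ cannot occur, because the middle vertex would own two arcs. So the resulting word changes letter at most $9\theta t+1$ times. The number of such words is at most
$$3\sum_{i\le9\theta t+1}\binom ti2^i\le3\theta^{-9\theta t-1}(1+2\theta)^t\le Ce^{t/900}.$$
Fix the ownership and the word.

*Suppose at least $t/100$ letters are $\uparrow$.* Build the path forwards from $v_0$. Each $\uparrow$ step is forced, so there are at most $nb^{0.99t}$ paths.

*Otherwise* only $u\le t/50$ letters differ from $\downarrow$. Build the path backwards from $v_t$. Each $\downarrow$ step is forced. Each other step is specified by the index of an incoming arc, and these $u$ positive integers sum to at most $10bt$. So the number of paths is at most
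$$n\binom{10bt}{u}\le n(500eb)^{t/50}\le nb^{0.99t}.$$

The total is at most $Cne^{t/900}b^{0.99t}\le Cnb^te^{-t/200}$. ∎

The *static walk* follows uniformly random arcs of the fixed digraph $G_\sigma$ until it reaches a non-full bucket. Put $\tau_0=Mb^M/\theta$.

**Lemma 7.** For every placement of a good set, the static walk $(X_s)$ satisfies
$$\sum_v\Pr(X_0,\dots,X_t\text{ are distinct and full}\mid X_0=v)\le Cne^{-t/\tau_0}.$$

*Proof.* Let $B=R_M$, so $|B|\le\alpha n$ by (G4). Buckets that start a heavy chain contribute at most $ne^{-t}$. Among the other trajectories, those with at most $\theta t$ visits outside $B$ contribute at most $Cne^{-t/200}$, by (G1) and Lemma 6.

Each remaining trajectory has at least $\theta t/M$ visits outside $B$ at times at least $M$ apart, chosen greedily. From outside $B$, the walk stops within $M$ steps with probability at least $b^{-M}$. By the strong Markov property, these trajectories contribute at most $n(1-b^{-M})^{\theta t/M-1}\le2ne^{-t/\tau_0}$. ∎

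## 4. Proof of Theorem 1

Part 1 follows from Lemma 4 and Proposition 5.

Let $X_0,X_1,\dots$ now be the buckets tried by the real insertion. Then $T>t$ exactly when $X_0,\dots,X_t$ are full. Up to and including its first repeated bucket, this is the static walk. Below, an event involving $X_s$ includes the requirement that the walk reaches time $s$.

**Repeats are rare.** Assume $K\cup\{x\}$ is good. The insertion traces a non-backtracking walk in the incidence graph, even after repeats. Each possible continuation by $r$ evictions has probability $b^{-r}$.

In a connected graph with at most one cycle, at most two non-backtracking walks of a given length join two given vertices, one for each direction round the cycle. So by (G3), for all $s$ and $v$,
$$\Pr(X_{s+r}=v\mid\text{history up to time }s)\le2b^{-r}.\tag{2}$$

Let $s<s'$. If $s'-s\ge r$, then (2) gives $\Pr(X_s=X_{s'})\le2b^{-r}$.

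Suppose instead that $s\ge r$ and $s'-s<r$. If $X_s=X_{s'}$, the walk between these times contains a cycle with fewer than $r$ buckets. This must be the unique cycle in the $2r$-ball of $X_{s-r}$, which is determined at time $s-r$. One of $X_s,\dots,X_{s'-1}$ lies on it. By (2), this has probability at most $2r^2b^{-r}$.

Put $L=r+\lceil2\tau_0\log n\rceil\le3\tau_0\log n$. A union bound gives
$$\Pr\big(X_s=X_{s'}\text{ for some }s<s'\le L\text{ with }s\ge r\text{ or }s'-s\ge r\big)\le n^{-1/200}.\tag{3}$$

**Part 3.** At time $r$ the table holds a placement of a good set. By Lemma 7, the probability that $X_r,\dots,X_L$ are distinct and full is at most $C/n$. With (3), this gives $\Pr(T>L)\le n^{-1/300}$.

This bound holds for every placement, every unplaced key and every first bucket, so it can be iterated. For $t\ge L$,
$$\Pr(T>t)\le n^{-\lfloor t/L\rfloor/300}\le e^{-t/(1800\tau_0)}.\tag{4}$$

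**Part 2.** We may assume that $K$ is good and, by (4), that $t<L$. Now $X_0$ is uniform. If the first repeat is not of the kind in (3), then the $2r$-ball of $X_0$ in the incidence graph of $K$ contains a cycle. By Lemma 7, (G3) and (3),
$$\Pr(T>t,\ K\cup\{x\}\text{ good})\le Ce^{-t/\tau_0}+n^{-1/2}+n^{-1/200}\le Ce^{-t/(600\tau_0)}.$$

Since probabilities are at most 1, parts 2 and 3 hold for any $\tau\ge C\tau_0$. Finally,
$$Mb^M\le(eb)^M\le b^{C\log b}\varepsilon^{-1-C/\log b}.\qquad∎$$

## 5. Most buckets have logarithmic height

We now prove Proposition 5. By adding keys and adjusting $C$, we may assume that $\varepsilon\le\varepsilon_0$ for a small absolute constant $\varepsilon_0$, and that $m=|K|=\lfloor(c^*-\varepsilon)\ell n\rfloor$.

### 5.1 Known facts

Put
$$p_j(y)=\frac{e^{-y}y^j}{j!},\quad Q_j=\sum_{i\ge j}p_i,\quad \Lambda(y)=\frac y{Q_\ell(y)^{d-1}},\quad\rho(y)=\frac{b\,p_\ell(y)}{Q_\ell(y)} .$$

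**(F1) The threshold** [L, Theorem 1]. Let $z^*$ be the point where the increasing function $zQ_\ell(z)/Q_{\ell+1}(z)$ equals $d\ell$, and let $\lambda^*=\Lambda(z^*)$. Then $c^*=\lambda^*/(d\ell)$.

The limiting mean bucket degree is thus $\lambda=\lambda^*-d\ell\varepsilon$.

In a round of *peeling*, every key that touches a bucket of current degree at most $\ell$ is removed. We say it is removed *through* that bucket. The *core* $H$ is the set of buckets whose degree always exceeds $\ell$. The keys never removed are the *core keys*, and they are exactly the keys with all hash values in $H$. The *core degree* of a bucket counts its incidences with core keys.

**(F2) The core** [Mo, CW]. Suppose $\lambda>\min\Lambda$. Let $z$ be the largest solution of $\Lambda(z)=\lambda$, and let $q=Q_\ell(z)$.

* For fixed $k$, whp $(q_k^d+o(1))m$ keys survive $k$ rounds, where $q_0=1$, $q_{k+1}=f(q_k)$ and $f(y)=Q_\ell(\lambda y^{d-1})$.
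* Whp there are $(q^d+o(1))m$ core keys and $(Q_{\ell+1}(z)+o(1))n$ core buckets. For each $j>\ell$, whp $(p_j(z)+o(1))n$ buckets have core degree $j$.
* Given the core keys and core degrees, the core incidences are assigned to buckets uniformly at random.

Consequently the core converges locally in probability to a Galton–Watson tree. The root bucket has $D_0$ keys, where $D_0$ is $\mathrm{Poi}(z)$ conditioned to exceed $\ell$. Each key has $d-1$ child buckets. Each non-root bucket has $N$ further keys, where $N$ is $\mathrm{Poi}(z)$ conditioned to be at least $\ell$.

**(F3) Variable capacities** (the general limit theorem of [L]; see also [LLM]). Consider incidence graphs in which keys have degree $d$ and each bucket has its own nonnegative integer capacity. Suppose they converge locally in probability to the unimodular bipartite Galton–Watson tree in which a bucket's degree and capacity have the law of $(D,W)$, with finite means. Then the least possible fraction of unplaced keys converges in probability to $\max_{0\le x\le1}\Psi(x)$, where
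$$\Psi(x)=\pi(x)^d-\frac d{\mathbb ED}\,\mathbb E\big[W\mathbf 1\{\mathrm{Bin}(D,x)>W\}\big],\qquad
\pi(x)=\frac{\mathbb E\big[D\mathbf 1\{\mathrm{Bin}(D-1,x)\ge W\}\big]}{\mathbb ED}.$$

### 5.2 Estimates for the core

**Lemma 8.** We have $\rho(z^*)<1$. The function $F(y)=Q_\ell(y)^d-(d\ell/\lambda^*)Q_{\ell+1}(y)$ vanishes at $0$ and $z^*$, and is negative in between.

*Proof.* We have $y\Lambda'/\Lambda=1-\rho$, and $\rho$ decreases strictly from $b$ to $0$. So $\Lambda$ first decreases from $+\infty$ and then increases. By (F1), $F(0)=F(z^*)=0$. Also
$$F'(y)=d\,y\,p_{\ell-1}(y)\big(1/\Lambda(y)-1/\lambda^*\big).$$
If $\rho(z^*)\ge1$, then $F'<0$ throughout $(0,z^*)$, which is impossible. So $z^*$ lies on the increasing branch of $\Lambda$, and $F$ first decreases and then increases on $[0,z^*]$. ∎

In particular, $z$ is a smooth function of $\lambda$ near $\lambda^*$, and it equals $z^*$ there.

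Given an integer $g$, call a core bucket *thick* if its core degree is at least $\ell+g$, and *thin* otherwise. Two core buckets are adjacent if they share a core key.

**Lemma 9.** There are absolute constants $\varepsilon_0,\kappa,a_1>0$, and for each $(d,\ell)$ an integer $g$ with $\max(2,ab)\le g\le b$, such that for $\varepsilon\le\varepsilon_0$ we have $\lambda>\min\Lambda$ and:

(a) $\phi(H)\ge(a_1\ell\varepsilon-o(1))n$ whp;

(b) $q_k-q\le e^{-abk}$ for all $k$;

(c) for $s\ge4$, the root of the limit tree lies in a connected set of $s$ buckets with fewer than $\kappa s$ thick ones with probability at most $Ce^{-abs}$.

*Proof.* By (F2), $\phi(H)/n$ tends to $\ell Q_{\ell+1}(z)-zQ_\ell(z)/d$. This vanishes at $\lambda^*$, and its derivative in $\lambda$ is $-q^d/d$. Since $q$ increases with $\lambda$, the limit is at least $\ell\varepsilon q^d$. So for (a) it suffices to bound $q^d$ below.

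For (c), we find $Z>1$, $y\ge e^{ab}$ and $w\in(0,1)$ such that $w^\kappa\ge y^{-1/2}$, $\mathbb EZ^{(d-1)D_0}\le C$, and, for a non-root bucket,
$$\Pr(\text{thick})+y\,\mathbb E[Z^{(d-1)N};\text{thin}]+yw\,\mathbb EZ^{(d-1)N}\le Z.\tag{5}$$

To see that this suffices, truncate the tree of buckets at depth $s$. Call a subtree containing the root *saturated* if it contains all thin children of its members. Give it weight $y^{\text{size}}w^{\#\text{thick}}$.

By (5) and induction from the leaves, the expected total weight of the possible choices at and below a given child is at most $Z$. The three terms cover omitting a thick child, including a thin child, and including a thick child. So the expected total weight of the saturated subtrees is at most $Cy$.

A set as in (c) extends, by adding only thin buckets, to a saturated subtree of weight at least $y^sw^{\kappa s}\ge y^{s/2}$. By Markov's inequality this has probability at most $Cy^{1-s/2}\le Cy^{-s/4}$.

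*Large $b$.* Take $g=\lfloor b/2\rfloor$ and $\varepsilon_0\le0.01$. Then $\ell+g\le0.75d\ell$. A Poisson variable of mean at least $0.95d\ell$ is at most $0.75d\ell$ with probability at most $e^{-a_0b}$, for an absolute $a_0>0$.

It follows that $\lambda^*\ge z^*>0.99d\ell$. Hence $\lambda>0.98d\ell>\Lambda(0.95d\ell)$, and so $z>0.95d\ell$. This gives $q^d\ge1/2$, and $f'\le2b^2e^{-a_0b}$ on $[q,1]$. Since $f(q)=q$, (a) and (b) follow.

For (c), take $Z=1+b^{-2}$, $y=e^{a_0b/2}$, $w=y^{-2}$ and $\kappa\le1/4$. Since $Z^{d-1}\le e^{1/b}$ and $z\le2b$, the moments $\mathbb EZ^{(d-1)N}$ and $\mathbb EZ^{(d-1)D_0}$ are at most $C$. Also $Z^{(d-1)N}\le e^2$ for a thin bucket. So the left side of (5) is at most $1+Ce^{-a_0b/2}\le Z$.

*The remaining pairs $(d,\ell)$.* There are finitely many, so constants may depend on the pair. Take $g=2$. Part (a) follows by continuity at $\lambda^*$.

For (b), note that $f(u)<u$ on $(q,1]$, and that $f'(q)=\rho(z)<1$ for $\lambda$ near $\lambda^*$. By compactness, $(f(u)-q)/(u-q)$ is uniformly bounded away from 1.

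For (c), a non-root bucket is thin exactly when $N=\ell$. This has probability $p=\rho(z)/b$. At $z=z^*$, $y=1$ and $w=0$, the left side of (5) is $1-p+pZ^b$. Since $pb<1$, this is strictly less than $Z$ for some $Z>1$. The inequality persists for some $y>1$ and $w>0$, and all $z$ near $z^*$. Finally take $\kappa$ small. ∎

We now fix $\eta=\min(\theta,\kappa/4)$, and with it $\alpha$.

### 5.3 Large sets that miss part of the core have large slack

**Lemma 10.** If $\varepsilon_0$ is small enough, then whp every bucket set $R$ with $|R|\ge\alpha n$ and $|H\setminus R|\ge\alpha n$ satisfies
$$\phi(R)\ge a\ell\min(|R|,n-|R|).$$

The point is that $a$ does not depend on $\varepsilon$. Below, $\operatorname{Ent}$ is the binary entropy and $\operatorname{KL}$ is the binary relative entropy.

*Proof for large $b$.* Let $x=|R|/n$, $u=\min(x,1-x)\ge\alpha$ and $x'=x-u/4$. Since $e(R)$ is dominated by $\mathrm{Bin}(\ell n,x^d)$,
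$$\Pr(\phi(R)\le\ell un/4)\le\exp\big(-\ell n\operatorname{KL}(x'\|x^d)\big).$$
We have $x'-x^2\ge u/4$, and $s(1-s)\le2u$ for $s\in[x^2,x']$. Hence $\operatorname{KL}(x'\|x^d)\ge\operatorname{KL}(x'\|x^2)\ge u/64$. Also
$$\operatorname{KL}(x'\|x^d)\ge dx'\log(1/x)-\operatorname{Ent}(x')\ge 3du/8-Cu\log b .$$
As $\max(d,\ell)\ge\sqrt b$, the probability is at most $\exp(-un\sqrt b/64)$ for large $b$. There are at most $\exp(Cun\log b)$ sets of this size, so a union bound suffices.

*Proof for the remaining pairs.* Fix $(d,\ell)$. It suffices to prove $\phi(R)\ge\delta n$ for some $\delta=\delta(d,\ell)>0$.

**Step 1: reduction to the core.** Delete the non-core buckets from $R$ one at a time, in the order in which peeling reduces their degrees to at most $\ell$. Each deletion lowers $e(\cdot)$ by at most $\ell$, so the slack never increases.

If $|R\cap H|<\alpha n$, we pass through a set $R'$ of size $\lfloor\alpha n\rfloor$. By (G1), $(d-1)e(R')\le(1+\eta)|R'|$, so $\phi(R)\ge\phi(R')\ge\ell|R'|/3$.

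It remains to treat *balanced* sets, meaning $S\subseteq H$ with $|S|\ge\alpha n$ and $|H\setminus S|\ge\alpha n$.

**Step 2: balanced sets split many keys.** A core key is *split* by $S$ if it has hash values both inside and outside $S$. Condition on the $m'$ core keys and on the core degrees $D_v$. Write $\operatorname{vol}(S)=\sum_{v\in S}D_v=s\,dm'$. For balanced $S$, the fraction $s$ is bounded away from 0 and 1. Since $D_v\ge\ell+1$,
$$\prod_{v\in H}\big(s^{D_v/(\ell+1)}+(1-s)^{D_v/(\ell+1)}\big)\le1 .$$
Expanding the product shows that at most $\exp(dm'\operatorname{Ent}(s)/(\ell+1))$ sets have this volume.

The core incidences located in a given $S$ form a uniformly random subset of size $s\,dm'$. There are $\exp(dm'\operatorname{Ent}(s)-o(n))$ such subsets. At most $\exp(m'\operatorname{Ent}(s)+\beta n)$ of them split fewer than $\delta_1n$ keys, where $\beta\to0$ as $\delta_1\to0$. Now
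$$d-1-\frac d{\ell+1}=\frac{b-1}{\ell+1}>0 .$$
So for some $\delta_1=\delta_1(d,\ell)>0$, whp every balanced $S$ splits at least $\delta_1n$ keys. Consequently
$$\operatorname{vol}(S)/d-e(S)\ge\delta_1n/d.\tag{6}$$

**Step 3: a perturbation.** Independently with probability $\xi$, *pin* each core key to a uniformly random one of its hash values. Let $J_v$ be the number of keys pinned to $v$, and give $v$ the residual capacity $W_v=(\ell-J_v)^+$.

Let $U$ be the least number of unpinned core keys that must be left unplaced under these capacities. Put $Y=U+\sum_{v\in H}(J_v-\ell)^+$.

For every $S\subseteq H$, the quantity $Y$ is at least the number of unpinned keys inside $S$ minus $\sum_{v\in S}(\ell-J_v)$. Average over the pinning and use (6). Whp, for every balanced $S$,
$$\phi(S)\ge\xi\delta_1n/d-\mathbb E[Y\mid\text{core}].\tag{7}$$

The residual instance satisfies the hypothesis of (F3), with the following law. Each of $D_0$ keys is independently pinned here with probability $\xi/d$, and pinned elsewhere with probability $\xi(d-1)/d$. Then $D$ counts the unpinned keys, $J$ counts the keys pinned here, and $W=(\ell-J)^+$.

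Write $\Psi_\xi$ for the resulting function in (F3). It is smooth in $(x,\xi,z)$, since $D_0$ has Poisson tails. As $Y/n$ is bounded, (F3) gives, whp,
$$\mathbb E[Y\mid\text{core}]/n\le\ell\max_x\Psi_\xi(x)+\mathbb E(J-\ell)^++o(1).\tag{8}$$

**Step 4: the perturbation costs $o(\xi)$.** First take $z=z^*$, so that $\mathbb ED_0=d\ell$. Clearly $\mathbb E(J-\ell)^+=O(\xi^2)$. Poisson thinning gives $\Psi_0(x)=F(z^*x)/q^d$, which is negative on $(0,1)$ by Lemma 8.

At $x=0$ we have $\pi(0)=O(\xi)$, so $\Psi_\xi(0)=O(\xi^2)$.

At $x=1$ we have $1-\pi(1)=\mathbb E[D\mathbf 1\{D\le W\}]/\mathbb ED=O(\xi)$, so
$$\Psi_\xi(1)=1-\frac{d\,\mathbb E\min(D,W)}{\mathbb ED}+O(\xi^2).$$
If at most one of a bucket's keys is pinned, then $\min(D,W)=\ell-J$. Therefore $\mathbb E\min(D,W)=(1-\xi)\ell+O(\xi^2)$, while $\mathbb ED=(1-\xi)d\ell$. So $\Psi_\xi(1)=O(\xi^2)$.

Thus $\Psi_\xi=\Psi_0+\xi\psi+O(\xi^2)$ uniformly on $[0,1]$, where $\psi$ is continuous and $\psi(0)=\psi(1)=0$. Near the endpoints, $\Psi_0\le0$ and $\psi$ is small. Elsewhere, $\Psi_0$ is bounded above by a negative constant. It follows that $\max_x\Psi_\xi(x)=o(\xi)$ as $\xi\to0$.

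Fix $\xi$ so that, at $z=z^*$, the first two terms on the right of (8) total at most $\xi\delta_1/(4d)$. By continuity in $z$, they total at most $\xi\delta_1/(3d)$ for all $\varepsilon\le\varepsilon_0$, once $\varepsilon_0$ is small enough. Then (7) gives $\phi(S)\ge\xi\delta_1n/(2d)$. ∎

### 5.4 Proof of Proposition 5

**Step 0: it suffices to treat placements of all of $K$.** This is the monotonicity argument of Edmonds and Karp [EK]. Whp $K$ has a placement. Take a placement of a proper subset, and a missing key $x$. Some bucket of $x$ has finite height, since otherwise the buckets of infinite height would form a set of negative slack.

Put $x$ in its lowest bucket, and shift keys along a shortest path to a non-full bucket. Every moved key lands in one of its lowest buckets. So the old height drops by at most 1 along every arc of the new digraph, and it is 0 on all buckets that are still non-full. Hence no height decreases. Repeat until all of $K$ is placed.

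Now fix any placement of $K$. All the whp events used below depend only on the hash values.

**Step 1: many core buckets are low.** We claim that if a key $x$ is removed in round $j$ through $u$, and is stored in $v\ne u$, then $v$ has height at most $j$.

There is an arc $v\to u$, so we may assume that $u$ is full. At the start of round $j$, at most $\ell-1$ remaining keys other than $x$ touched $u$. So $u$ stores a key removed in an earlier round. That key was not removed through $u$, since $x$ would have been removed with it. By induction $u$ has height at most $j-1$, which proves the claim.

Let $k=\lceil C(1+b^{-1}\log(1/\varepsilon))\rceil$. Call a core bucket *bad* if it lies in a connected set of $s\in[k,3bk]$ core buckets with fewer than $\kappa s$ thick ones. For large $C$, (F2) and Lemma 9 show that whp:

* at most $a_1\ell\varepsilon n/4$ non-core keys survive $k$ rounds;
* at most $a_1\varepsilon n/4$ core buckets are bad;
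* all but $o(n)$ buckets have an acyclic $k$-ball.

Exactly $\phi(H)$ slots in $H$ are empty or hold a non-core key. No key is removed through a core bucket. So Lemma 9(a) and the claim give a set $A_0\subseteq H$ of at least $a_1\varepsilon n/2$ buckets, each with height at most $k$ and with an acyclic $k$-ball.

**Step 2: the low set grows geometrically.** At most $\ell$ incidences at a bucket are used to store keys there. Every other incidence gives an incoming arc. So we can *select* one incoming arc at each thin core bucket, and $g$ at each thick one, all arising from core keys. The selected arcs lie inside $H$ and form a graph of maximum degree at most $g+b\le2b$.

Let $A_{i+1}$ consist of $A_i$ and the tails of the selected arcs into $A_i$. Heights in $A_i$ are at most $k+i$.

Following selected arcs backwards gives a non-backtracking walk in the incidence graph. Started in $A_0$, its first $k$ steps visit distinct buckets. So for $i\ge k$, every component of the selected graph on $A_i$ has at least $k$ buckets.

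Split each component into connected pieces with sizes in $[k,3bk]$. To do this, root a spanning tree and repeatedly cut off a minimal descendant subtree with at least $k$ vertices. Add the final remainder to the last piece.

A piece whose thick fraction is below $\kappa$ consists of bad buckets. Such pieces therefore cover at most half of $A_i$. Hence at least $\kappa|A_i|/2$ buckets of $A_i$ are thick, and $A_{i+1}$ spans at least $(1+\kappa(g-1)/2)|A_i|$ arcs. If $|A_{i+1}|\le\alpha n$, then (G1) gives
$$|A_{i+1}|\ge\gamma|A_i|,\qquad\gamma=\frac{1+\kappa(g-1)/2}{1+\eta}\ge\max(1+a,\,ab).$$
So more than $\alpha n$ core buckets have height at most
$$i_0=2k+\Big\lceil\frac{\log(2/(a_1\varepsilon))}{\log\gamma}\Big\rceil\le\Big(1+\frac C{\log b}\Big)\log_b\frac1\varepsilon+C .$$

**Step 3: almost all buckets are low.** For $i\ge i_0$ we have $|H\setminus R_i|\ge\alpha n$. As long as $|R_i|\ge\alpha n$, Lemma 10 and (1) give
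$$|R_i|-|R_{i+1}|\ge a\min(|R_i|,n-|R_i|).$$
So $|R_i|<\alpha n$ after at most $C\log(1/\alpha)\le C\log b$ further steps. This proves Proposition 5 and completes the proof of Theorem 1. ∎

## 6. Proof of Theorem 2

For bounded $b$ the statement is trivial once $C$ is large. So assume that $p=\frac15\log(b/2)\ge2$.

Whp (G1) and (G3) hold. Whp the buckets of degree above $20b$ have total degree at most $\varepsilon n$, because $2b\Pr(\mathrm{Poi}(2b)\ge20b)<e^{-2b}$.

Fix a placement. Let $E_0$ be the set of buckets that are non-full or have degree above $20b$. Let $E$ consist of $E_0$ and the tails of all arcs into $E_0$. At most $\varepsilon\ell n$ buckets are non-full, so $|E|\le Cb^2\varepsilon n$.

Let $P$ be the transition matrix of the static walk, restricted to the complement of $E_0$. Its row sums are at most 1 and its column sums are at most 20. Put $f_s=\mathbf 1P^s$. Norms below are taken with respect to the uniform probability measure on buckets.

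For a nonnegative matrix $A$, Hölder's inequality gives
$$\|fA\|_p\le(\text{max row sum})^{1/p}\,(\text{max column sum})^{1-1/p}\,\|f\|_p.$$

Let $U$ be a bucket set with $|U|\le\alpha n$. By (G1) and Hall's theorem, the arcs inside $U$ can be assigned to their endpoints with at most two arcs per bucket. This splits the restriction $P_U$ into a matrix with row sums at most $2/b$ and a matrix with column sums at most $2/b$. Therefore
$$\|fP_U\|_p\le\big(20(2/b)^{1/p}+(2/b)^{1-1/p}\big)\|f\|_p\le21e^{-5}\|f\|_p\le\tfrac12\|f\|_p .$$

Now take $U=\{v:\max(f_s(v),f_{s+1}(v))>2/\alpha\}$. Each $f_s$ has sum at most $n$, so $|U|\le\alpha n$. Pointwise,
$$f_{s+1}\le40/\alpha+f_sP_U .$$
By induction, $\|f_s\|_p\le80/\alpha$ for all $s$.

Start the static walk at a uniform bucket. It starts in $E$ with probability $|E|/n$. If it first enters $E$ at a time $s\ge1$, it has avoided $E_0$ up to and including that time. So for every $s\ge0$, the probability of first entering $E$ at time $s$ is at most
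$$\frac{80}\alpha\Big(\frac{|E|}n\Big)^{1-1/p}\le b^C\varepsilon^{1-C/\log b}.$$

With a larger $C$, the first $\lfloor b^{-C}\varepsilon^{-1+C/\log b}\rfloor$ buckets visited are therefore all full with probability at least $3/4$. By (G3), the real walk agrees with the static walk for this bounded number of steps, except with probability at most $n^{-1/2}$. ∎

## References

* [BF] T. Bell, A. Frieze. O(1) expected insertion for random walk d-ary cuckoo hashing up to the load threshold. FOCS 2024; arXiv:2401.14394, version of December 2025.
* [BK] T. Bell, W. Kuszmaul. Fast insertion for bucketized cuckoo hashing. 2026.
* [CSW] J. Cain, P. Sanders, N. Wormald. The random graph threshold for k-orientability and a fast algorithm for optimal multiple-choice allocation. SODA 2007.
* [CW] J. Cain, N. Wormald. Encores on cores. Electron. J. Combin. 13 (2006).
* [DGM] M. Dietzfelbinger, A. Goerdt, M. Mitzenmacher, A. Montanari, R. Pagh, M. Rink. Tight thresholds for cuckoo hashing via XORSAT. arXiv:0912.0287.
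* [DW] M. Dietzfelbinger, C. Weidling. Balanced allocation and dictionaries with tightly packed constant size bins. Theoret. Comput. Sci. 380 (2007).
* [EK] J. Edmonds, R. Karp. Theoretical improvements in algorithmic efficiency for network flow problems. J. ACM 19 (1972).
* [FJ] A. Frieze, T. Johansson. On the insertion time of random walk cuckoo hashing. arXiv:1602.04652.
* [FKP] N. Fountoulakis, M. Khosla, K. Panagiotou. The multiple-orientability thresholds for random hypergraphs. arXiv:1309.6772.
* [FM] A. Frieze, P. Melsted. Maximum matchings in random bipartite graphs and the space utilization of cuckoo hash tables. Random Structures Algorithms 41 (2012); arXiv:0910.5535.
* [FMM] A. Frieze, P. Melsted, M. Mitzenmacher. An analysis of random-walk cuckoo hashing. SIAM J. Comput. 40 (2011).
* [FP] N. Fountoulakis, K. Panagiotou. Sharp load thresholds for cuckoo hashing. Random Structures Algorithms 41 (2012).
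* [FPe] A. Frieze, S. Petti. Balanced allocation through random walk. arXiv:1708.04945.
* [FPS] N. Fountoulakis, K. Panagiotou, A. Steger. On the insertion time of cuckoo hashing. SIAM J. Comput. 42 (2013).
* [FPSS] D. Fotakis, R. Pagh, P. Sanders, P. Spirakis. Space efficient hash tables with worst case constant access time. Theory Comput. Syst. 38 (2005).
* [FR] D. Fernholz, V. Ramachandran. The k-orientability thresholds for $G_{n,p}$. SODA 2007.
* [KM] W. Kuszmaul, M. Mitzenmacher. Efficient d-ary cuckoo hashing at high load factors by bubbling up. arXiv:2501.02312.
* [L] M. Lelarge. A new approach to the orientation of random hypergraphs. SODA 2012; arXiv:1201.5335.
* [LLM] M. Leconte, M. Lelarge, L. Massoulié. Convergence of multivariate belief propagation, with applications to cuckoo hashing and load balancing. SODA 2013.
* [Mi] M. Mitzenmacher. Some open questions related to cuckoo hashing. ESA 2009.
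* [Mo] M. Molloy. Cores in random hypergraphs and Boolean formulas. Random Structures Algorithms 27 (2005).
* [W] S. Walzer. Insertion time of random walk cuckoo hashing below the peeling threshold. arXiv:2202.05546.
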